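# A large-deviation Park–Pham theorem and optimal hypergraph containers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal H$ be a hypergraph with edges of size at most $r$, and let $c_q(\mathcal H)$ be the least $q$-weight of a cover of $\mathcal H$. We prove that a $p$-random set of vertices contains no edge with probability at most $\exp(-c_q(\mathcal H))$ whenever $p\ge Cq\log r$. There is no restriction on the value of $c_q(\mathcal H)$ or on the number of vertices, and the factor $\log r$ is best possible. This answers a question of Campos and Samotij and extends the Park–Pham theorem from constant probabilities to all probabilities. The proof also gives a container lemma whose dependence on $r$ is optimal.

## 1. Introduction

Throughout, $\mathcal H$ is a family of nonempty subsets, called edges, of a set $V$ with $N\ge1$ elements. It is *$r$-bounded* if all edges have size at most $r$. We always assume $r\ge2$, and logarithms are natural. We write $\mathcal I(\mathcal H)$ for the family of sets containing no edge, and $V_p$ for the random set containing each vertex independently with probability $p$.

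A *cover* of $\mathcal H$ is a family $\mathcal G$ of nonempty sets such that every edge contains a member of $\mathcal G$. For $q\in(0,1]$, put

$$w_q(\mathcal G)=\sum_{T\in\mathcal G}q^{|T|},\qquad c_q(\mathcal H)=\min\{w_q(\mathcal G):\mathcal G\text{ covers }\mathcal H\}.$$

Covering by singletons gives $c_q(\mathcal H)\le qN$. More generally, for $C\subseteq V$,

$$c_q(\mathcal H)\le q|V\setminus C|+c_q(\mathcal H[C]).\tag{1}$$

Harris's inequality [7] says that decreasing events in a product space are positively correlated. Applied to the members of a cover, it gives

$$\mathbb P\big(V_p\in\mathcal I(\mathcal H)\big)\ge\exp\big(-2c_p(\mathcal H)\big)\qquad(p\le1/2).\tag{2}$$

Campos and Samotij [5, Section 7] asked how close this bound is to the truth.

**Question.** What is the smallest $K(r)$ such that, for every $r$-bounded $\mathcal H$ and every $p$,
$$\mathbb P\big(V_p\in\mathcal I(\mathcal H)\big)\le\exp\big(-c_{p/K(r)}(\mathcal H)\big)\,?$$

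They proposed it as a route past the "second-moment barrier" in the container method of Balogh, Morris and Samotij [2] and Saxton and Thomason [12]. They also observed that $K(r)=O(\log r)$ would imply the Kahn–Kalai conjecture.

### Previous results

* Campos and Samotij showed that $\Omega(\log r)\le K(r)\le O(r^2)$. The upper bound uses Janson's inequality.
* Park and Pham [11], building on [1, 6], proved the Kahn–Kalai conjecture: if $c_q(\mathcal H)>1/2$ and $p\ge Cq\log r$, then $V_p$ is independent with probability at most $1/2$. Bell [3] improved the probability to $\exp(-\Omega(p/q))$. These bounds do not use the size of $c_q(\mathcal H)$ beyond its exceeding $1/2$.
* Very recently, Campos and Cheng [4] deduced from a lemma of [5] a container lemma with logarithmic dependence on the parameters. It yields a strong probability bound under the hypothesis $c_q(\mathcal H)\ge4\delta qN$ (see [13, Theorem 2.1]). This hypothesis measures $c_q(\mathcal H)$ against its largest possible value $qN$.

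### New results

Our main theorem holds for every value of $c_q(\mathcal H)$, with no loss depending on $N$ or on the ratio $c_q(\mathcal H)/(qN)$. Constants are not optimised.

**Theorem 1.** *Let $\mathcal H$ be $r$-bounded, let $0<p<1$, and let $0<q\le p/(2^{37}\log r)$. Then*

$$\mathbb P\big(V_p\in\mathcal I(\mathcal H)\big)\le\exp\Big(-\frac{p}{320\,q}\,c_q(\mathcal H)\Big)\le\exp\big(-c_q(\mathcal H)\big).$$

*Consequently, $K(r)=\Theta(\log r)$.*

Every nonempty decreasing family has the form $\mathcal I(\mathcal H)$. So, up to a logarithmic change of density, (2) gives the correct exponent for every decreasing event, however unlikely.

For the rest of the paper, put
$$\kappa=2^{25}\log r.$$
A *container system* for $\mathcal H$ assigns to each $I\in\mathcal I(\mathcal H)$ a *fingerprint* $S$ and a *container* $C$ with $S\subseteq I\subseteq C$, in such a way that $C$ is determined by $S$.

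**Theorem 2.** *Let $\mathcal H$ be $r$-bounded and let $q,\delta\in(0,1]$.*

*(a) There is a container system in which every pair $(S,C)$ satisfies*
$$|S|\le\frac{2\kappa q}{\delta}\,|V\setminus C|\qquad\text{and}\qquad c_q(\mathcal H[C])\le\delta q|C|.$$

*(b) If $c_q(\mathcal H)\ge\delta qN$, there is a container system in which every pair $(S,C)$ satisfies*
$$|S|\le8\kappa qN+2\log(8/\delta)\qquad\text{and}\qquad|C|\le(1-\delta/2)N.$$

The factor $\log r$ in (a) is optimal (Section 5). The corresponding result in [5, Section 7] has fingerprints of size $2K(r)^2qN/\delta$.

To compare (b) with the usual codegree formulation, let $\Delta_\ell(\mathcal H)$ be the largest number of edges containing an $\ell$-set. Suppose that $\mathcal H$ is nonempty and $r$-uniform, and that

$$\Delta_\ell(\mathcal H)\le\Gamma q^{\ell-1}e(\mathcal H)/N\qquad(1\le\ell\le r).$$

Summing degrees over a cover gives $c_q(\mathcal H)\ge qN/\Gamma$. Thus (b) gives containers of size at most $(1-1/(2\Gamma))N$ with fingerprints of size $O(qN\log r+\log\Gamma)$. Under the same hypothesis, the efficient container lemma of [5] gives fingerprints of size $32\Gamma r^2qN$.

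Both theorems rest on a result about random greedy processes. By a *down-set* we mean a family $\mathcal D\subseteq2^V$ that contains $\emptyset$ and is closed under taking subsets. The vertices *blocked* by $W\in\mathcal D$ form the set

$$\operatorname{bl}(W)=\{v\in V:W\cup\{v\}\notin\mathcal D\}.$$

In the *random greedy process* $(W_t)_{t\ge0}$ on $\mathcal D$, we start from $W_0=\emptyset$. Each vertex has an independent exponential clock of rate one, and is added when its clock rings unless it is blocked.

**Theorem 3.** *Let $\mathcal H$ be $r$-bounded and let $\mathcal D\subseteq\mathcal I(\mathcal H)$ be any down-set. The random greedy process on $\mathcal D$ satisfies*
$$c_q(\mathcal H)\le2q\,\mathbb E|\operatorname{bl}(W_{\kappa q})|.$$

It is essential that the minimal non-members of $\mathcal D$ may be arbitrarily large. Only the edges of $\mathcal H$ are bounded.

### Attribution

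Section 2 uses the minimal-fragment idea of Park and Pham. Section 3 uses the set queries of [5, Section 6], within the algorithmic framework of Kleitman and Winston [9]. The new ingredients are the recursive encoding in Lemma 5 and the superposition argument in Section 4.2.

I have seen only excerpts of [4] and [13]. Theorem 2 and Proposition 7 may overlap with results in [4], and I claim no priority for the idea of a logarithmic container lemma. The main claims of novelty are Theorems 1 and 3. The proofs use no outside result other than Harris's inequality.

## 2. The random greedy process

Fix a down-set $\mathcal D$. The set $\operatorname{bl}(W)$ grows with $W$, so $\beta(t)=\mathbb E|\operatorname{bl}(W_t)|$ is nondecreasing.

### 2.1 Inserting vertices

The *history* of the process up to time $b$ consists of $W_b$ and the arrival times of its elements.

**Lemma 4.** *Fix $A\subseteq V$ and, for each $v\in A$, an interval $J_v\subseteq(0,b)$ of length $\ell$. Let $\mathcal E$ be a measurable set of histories on which $W_b\cap A=\emptyset$ and $W_b\cup A\in\mathcal D$. Suppose that the event $\mathcal E^+$ contains every history obtained from one in $\mathcal E$ by adding each $v\in A$ at a time in $J_v$. Then*
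$$\ell^{|A|}\,\mathbb P(\mathcal E)\le\mathbb P(\mathcal E^+).$$

*Proof.* Let $\alpha(W)=|V\setminus(W\cup\operatorname{bl}(W))|$. In state $W$, each of these $\alpha(W)$ vertices is added at rate one. For each $Z\in\mathcal D$, the histories with $W_b=Z$ therefore have density
$$\exp\Big(-\int_0^b\alpha(W_t)\,dt\Big)$$
with respect to Lebesgue measure on $(0,b)^Z$.

Adding $A$ to a history in $\mathcal E$ gives a valid history, since $W_b\cup A\in\mathcal D$. It enlarges the sets $W_t$, and $\alpha$ is decreasing, so the density does not decrease. As $A$ is fixed, the new history determines the old one and the inserted times. Integrating over $\mathcal E\times\prod_{v\in A}J_v$ proves the lemma. ∎

### 2.2 Stable sets have cheap covers

A *path* on $[a,b]$ is any nondecreasing family $(W_t)_{a\le t\le b}$ of members of $\mathcal D$. A set $B\subseteq V$ is *stable* for this path if

$$W_a\cup B\notin\mathcal D,\qquad\text{and}\qquad W_b\cup B'\in\mathcal D\ \text{ for all }B'\subseteq B\text{ with }|B'|\le\tfrac34|B|.$$

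We allow $B$ to meet $W_b$. The definition gives the following dichotomy.

> $(*)$ If $W_a\cup B\notin\mathcal D$, then either $B$ is stable, or there is $B'\subseteq B$ with $|B'|\le\frac34|B|$ and $W_b\cup B'\notin\mathcal D$.

**Lemma 5.** *Let $\Lambda=2^{15}$. For every integer $m\ge1$ and all $0\le a<b$, one can assign to each path on $[a,b]$ a family $\mathcal G_m[a,b]$ with the following properties.*

* **(P1)** *Every $T\in\mathcal G_m[a,b]$ satisfies $3m/4<|T|\le m$ and $W_b\cup T\notin\mathcal D$.*
* **(P2)** *Every stable set of size $m$ contains a member of $\mathcal G_m[a,b]$.*
* **(P3)** *When the path is the random greedy process,*
$$\mathbb E\sum_{T\in\mathcal G_m[a,b]}(b-a)^{|T|-1}\le\Lambda^{m-1}\beta(b).$$

The Park–Pham argument would count a set $T$ by inserting it into the random set and then recovering it. We cannot do that, because $W_b\cup T\notin\mathcal D$. Instead we insert about half of $T$ early in the interval. This turns a substantial part of the other half into a smaller instance of the same problem. That part is counted by induction and is never inserted. The remainder can then be inserted late in the interval.

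*Proof.* We use induction on $m$. Each family will depend only on the values of the path at finitely many fixed times, so all events below are measurable.

For $m=1$, take $\mathcal G_1[a,b]=\{\{v\}:v\in\operatorname{bl}(W_a)\}$. The three properties are immediate.

Let $m\ge2$, and put
$$h=\lfloor m/2\rfloor,\qquad n=m-h,\qquad\ell=(b-a)/5,\qquad t_j=a+j\ell\quad(0\le j\le5).$$
Note that $m/2\le n<m$. For a path $W$ on $[a,b]$, let

$$\mathcal K(W)=\bigcup_{j=1}^{3}\ \bigcup_{m'=1}^{n}\mathcal G_{m'}[t_j,t_{j+1}],$$

where the families on the right are those assigned to the restrictions of $W$. Thus $\mathcal K(W)$ depends only on the restriction of $W$ to $[t_1,t_4]$.

Call a set $O\subseteq V$ *old* if $|O|\le m$ and $W_a\cup O\notin\mathcal D$. This notion depends only on $W_a$.

**Construction.** Let $B$ be a stable set of size $m$. We produce three disjoint subsets $A_1,A_2,U$ of $B$.

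*Step 1.* The set $B$ is old. Choose an inclusion-minimal $F\subseteq B$ such that $W_b\cup F$ contains an old set. Then $F\cap W_b=\emptyset$ and $W_b\cup F\notin\mathcal D$, so stability gives $|F|>3m/4$. Moreover,

$$\text{every old set }O\subseteq W_b\cup F\text{ contains }F.\tag{3}$$

Indeed, $O\subseteq W_b\cup(O\cap F)$, so minimality forces $O\cap F=F$.

*Step 2.* Choose $A_1\subseteq F$ with $|A_1|=h$. By stability, $W'_t=W_t\cup A_1$ is a path on $[a,b]$. Also by stability, if $Q\subseteq B\setminus A_1$ and $W'_t\cup Q\notin\mathcal D$ for some $t\in[a,b]$, then

$$|Q|>\frac{3m}{4}-h=n-\frac m4\ge\frac n2.\tag{4}$$

The set $B\setminus A_1$ has size $n$, and $W'_{t_1}\cup(B\setminus A_1)\notin\mathcal D$. Starting from this set, apply $(*)$ to $W'$ successively on $[t_1,t_2]$, $[t_2,t_3]$ and $[t_3,t_4]$. If no stable set appeared, we would obtain a set $Q$ as above with $|Q|\le(3/4)^3n<n/2$, contrary to (4).

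So $B\setminus A_1$ contains a set that is stable for $W'$ on one of the three intervals. By (P2), we can choose
$$U\in\mathcal K(W')\quad\text{with}\quad U\subseteq B\setminus A_1.$$
By (P1) and (4), $|U|>n/2\ge m/4$.

*Step 3.* Put $A_2=F\setminus(A_1\cup U)$. The set $A_1\cup A_2$ lies in $F$. It also lies in $B\setminus U$, so it has fewer than $3m/4$ elements. Hence

$$W_b\cap(A_1\cup A_2)=\emptyset\qquad\text{and}\qquad W_b\cup A_1\cup A_2\in\mathcal D.\tag{5}$$

Let $\mathcal G_m[a,b]$ consist of all sets $T=A_1\cup A_2\cup U$ obtainable in this way, over all stable $B$ of size $m$ and all admissible choices. Since $F\subseteq T\subseteq B$, properties (P1) and (P2) hold.

**Counting.** Now let $W$ be the random greedy process. For a fixed triple of disjoint sets $(A_1,A_2,U)$, let $\mathcal E(A_1,A_2,U)$ be the event that the construction can produce this triple. Let $\mathcal E^+(A_1,A_2,U)$ be the event that both of the following hold:

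1. $U\in\mathcal K(W)$.
2. For some $Y\subseteq U$, the set $W_b\cup Y$ contains an old set, and every old subset of $W_b\cup Y$ contains $A_1\cup A_2$.

Take a history in $\mathcal E(A_1,A_2,U)$, together with a corresponding set $F$. Insert the elements of $A_1$ at arbitrary times in $(t_0,t_1)$, and those of $A_2$ at arbitrary times in $(t_4,t_5)$. Call the resulting path $W^+$.

On $[t_1,t_4]$ we have $W^+=W'$, so $W^+$ satisfies condition 1. Since $W^+_a=W_a$, the old sets are unchanged. With $Y=F\cap U$ we have $W^+_b\cup Y=W_b\cup F$, so $W^+$ satisfies condition 2 by (3). By (5), Lemma 4 applies and gives

$$\ell^{|A_1|+|A_2|}\,\mathbb P\big(\mathcal E(A_1,A_2,U)\big)\le\mathbb P\big(\mathcal E^+(A_1,A_2,U)\big).\tag{6}$$

For a given history and a given $U\in\mathcal K(W)$, at most $6^m$ pairs $(A_1,A_2)$ satisfy condition 2. Indeed, there are at most $2^m$ choices of $Y$. Given $Y$, fix one old set $O\subseteq W_b\cup Y$. Then $A_1$ and $A_2$ are disjoint subsets of $O$, which leaves at most $3^m$ choices.

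Using (6), this count, and (P3) on the three middle intervals, we obtain

$$
\begin{aligned}
\mathbb E\sum_{T\in\mathcal G_m[a,b]}\ell^{|T|-1}
&\le\sum_{A_1,A_2,U}\ell^{|U|-1}\,\mathbb P\big(\mathcal E^+(A_1,A_2,U)\big)\\
&\le6^m\,\mathbb E\sum_{U\in\mathcal K(W)}\ell^{|U|-1}\\
&\le6^m\cdot3\sum_{m'=1}^{n}\Lambda^{m'-1}\beta(b)\ \le\ 6^{m+1}\Lambda^{n-1}\beta(b).
\end{aligned}
$$

Replacing $\ell$ by $b-a=5\ell$ multiplies the left side by at most $5^{m-1}$. Since $m\le3h$ and $\frac65\cdot30^3<\Lambda$, we have
$$5^{m-1}6^{m+1}=\tfrac65\cdot30^m\le\Lambda^h.$$
As $h+n=m$, this proves (P3). ∎

### 2.3 Proof of Theorem 3

Put $s=2^{22}q$, $r_j=(3/4)^jr$ and $k=\lfloor\log_{4/3}r\rfloor+1$. Then $r_k<1$ and $k\le5\log r$, so $ks\le\kappa q$. Run the greedy process and define

$$\mathcal G=\bigcup_{j=1}^{k}\ \bigcup_{r_j<m\le r_{j-1}}\mathcal G_m[(j-1)s,\,js].$$

We claim that $\mathcal G$ always covers $\mathcal H$. Suppose that an edge $E$ contains no member of $\mathcal G$. We find sets $B_j\subseteq E$ with
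$$|B_j|\le r_j\qquad\text{and}\qquad W_{js}\cup B_j\notin\mathcal D\qquad(0\le j\le k).$$
Start with $B_0=E$. If $|B_{j-1}|\le r_j$, take $B_j=B_{j-1}$. Otherwise, (P2) shows that $B_{j-1}$ is not stable on $[(j-1)s,js]$, and $(*)$ supplies $B_j$. At the end $B_k=\emptyset$, which contradicts $W_{ks}\in\mathcal D$.

It remains to bound the weight. A member $T$ of $\mathcal G_m$ has $4|T|\ge3m+1$, so $|T|-1\ge\frac34(m-1)$. Therefore

$$q^{|T|}=q\,s^{|T|-1}\,2^{-22(|T|-1)}\le q\,s^{|T|-1}(2\Lambda)^{-(m-1)}.$$

Each value of $m$ occurs for at most one $j$. By (P3),

$$c_q(\mathcal H)\le\mathbb E\,w_q(\mathcal G)\le q\,\beta(\kappa q)\sum_{m\ge1}2^{-(m-1)}=2q\,\beta(\kappa q).\qquad∎$$

## 3. Containers

We use a fingerprint to replace $\mathcal I(\mathcal H)$ by a down-set in which no set blocks many new vertices relative to its size. This may create very large minimal non-members, which Theorem 3 permits.

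**Lemma 6.** *Let $\theta>0$ and $u\in(0,\infty]$. To each $I\in\mathcal I(\mathcal H)$ one can assign a set $S\subseteq I$ and a down-set $\mathcal D$, determined by $S$, such that $I\in\mathcal D\subseteq\mathcal I(\mathcal H)$ and the following hold. Here $X=\operatorname{bl}(\emptyset)$, and blocking refers to $\mathcal D$.*

*(i) $|S|\le\theta\min\{|X|,2u\}$.*

*(ii) Either $|X|\ge u$, or every $L\in\mathcal D$ with $|L|\le\theta u$ satisfies $|\operatorname{bl}(L)\setminus X|\le|L|/\theta$.*

*Proof.* Fix an ordering of the subsets of $V$. Start with $S=\emptyset$ and $\mathcal D=\mathcal I(\mathcal H)$. While (ii) fails, take the first set $L$ witnessing the failure and proceed as follows.

* If $L\subseteq I$, replace $S$ by $S\cup L$ and $\mathcal D$ by $\{A\subseteq V:A\cup L\in\mathcal D\}$.
* If $L\not\subseteq I$, replace $\mathcal D$ by $\{A\in\mathcal D:L\not\subseteq A\}$.

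In both cases the new family is a down-set, contains $I$, and is contained in the previous family. In particular, $X$ never shrinks.

In the first case, the new $X$ is the previous $\operatorname{bl}(L)$, so $|X|$ grows by more than $|L|/\theta$. In the second case, $L$ leaves $\mathcal D$. Thus $\mathcal D$ shrinks strictly at every step, and the procedure terminates with (ii) satisfied.

We have $|S|\le\theta|X|$ throughout. Before the last step $|X|<u$, and that step adds at most $\theta u$ elements to $S$. This proves (i).

Finally, each queried set $L$ lies in $I$ if and only if it lies in the final set $S$. Running the procedure with $S$ in place of $I$ therefore reproduces $\mathcal D$. ∎

**Proof of Theorem 2.** In both parts we apply Lemma 6 and take $C=V\setminus X$. Every member of $\mathcal D$ lies in $C$, so $I\subseteq C$. Let $W$ be the state of the greedy process on $\mathcal D$ at time $\kappa q$. Theorem 3, applied on the ground set $C$, gives

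$$c_q(\mathcal H[C])\le2q\,\mathbb E|\operatorname{bl}(W)\setminus X|.\tag{7}$$

The set $W$ is contained in the set of vertices of $C$ whose clocks have rung. Hence
$$\mathbb E|W|\le\kappa q|C|\qquad\text{and}\qquad\mathbb E\,e^{|W|}\le e^{2\kappa qN}.$$

(a) Take $u=\infty$ and $\theta=2\kappa q/\delta$. Part (i) gives the bound on $|S|$. By (ii) and (7),
$$c_q(\mathcal H[C])\le2q\,\mathbb E|W|/\theta\le\delta q|C|.$$

(b) Take $u=\delta N/2$, $z=4\kappa qN+\log(8/\delta)$ and $\theta=z/u$. Part (i) gives $|S|\le2z$. Suppose that $|X|<u$. By (ii) and Markov's inequality,

$$\mathbb E|\operatorname{bl}(W)\setminus X|\le\frac{\mathbb E|W|}{\theta}+N\,\mathbb P(|W|>z)\le\frac u4+Ne^{2\kappa qN-z}\le\frac{\delta N}{4}.$$

Now (1) and (7) give $c_q(\mathcal H)<qu+\delta qN/2=\delta qN$, a contradiction. So $|X|\ge\delta N/2$. ∎

## 4. Proof of Theorem 1

### 4.1 The dense case

**Proposition 7.** *Let $\mathcal H$ be $r$-bounded with $c_q(\mathcal H)\ge qN/4$, and let $2^{11}\kappa q\le p<1$. Then $\mathbb P(V_p\in\mathcal I(\mathcal H))\le e^{-pN/16}$.*

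*Proof.* Apply Theorem 2(a) with $\delta=1/8$. Every fingerprint has size at most $z=16\kappa qN\le pN/128$. By (1), every container satisfies $|V\setminus C|\ge N/8$.

If $V_p$ is independent, then $S\subseteq V_p\subseteq C$ for some fingerprint $S$ and its container $C$. Therefore

$$\mathbb P\big(V_p\in\mathcal I(\mathcal H)\big)\le e^{-pN/8}\sum_{S\subseteq V,\ |S|\le z}p^{|S|}\le e^{-pN/8}\cdot32^{z}\Big(1+\frac p{32}\Big)^{N}.$$

Each of the last two factors is at most $e^{pN/32}$. ∎

### 4.2 Superposition

When $c_q(\mathcal H)$ is much smaller than $qN$, there are too many fingerprints for this union bound. We therefore overlay many blown-up copies of $\mathcal H$ on one vertex set and apply the dense case to their union.

We may assume that $\mathcal H$ has an edge. Put
$$\omega=-\log\mathbb P\big(V_p\in\mathcal I(\mathcal H)\big)\in(0,\infty).$$
Our hypothesis is $p\ge2^{12}\kappa q$, and we must prove

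$$c_q(\mathcal H)\le320\,(q/p)\,\omega.\tag{8}$$

If $\omega\ge pN/32$, this follows from $c_q(\mathcal H)\le qN$. Otherwise, set

$$k=\Big\lfloor\frac{pN}{32\omega}\Big\rfloor\ge\frac{pN}{64\omega},\qquad M=2kN^2,\qquad V^*=(V\times[M])^k.$$

For $i\in[k]$, $a\in[M]$ and $v\in V$, define the *fibre* and the *block*

$$\Phi_{i,a,v}=\{x\in V^*:x_i=(v,a)\},\qquad\Phi_{i,a}=\bigcup_{v\in V}\Phi_{i,a,v}.$$

Every fibre has $n=(NM)^{k-1}$ points, and $|V^*|=nNM$.

Let $\mathcal H_{i,a}$ consist of all sets $\{x^v:v\in E\}$ with $E\in\mathcal H$ and $x^v\in\Phi_{i,a,v}$ for each $v\in E$. The hypergraph $\mathcal H^*=\bigcup_{i,a}\mathcal H_{i,a}$ is $r$-bounded. Put $p^*=p/n$ and $q^*=2q/n$, so that $p^*\ge2^{11}\kappa q^*$.

**Step 1: $\mathcal H^*$ has a cheap cover.** The set $V^*_{p^*}$ meets the fibres of a given block independently, each with probability at most $p$. It is therefore independent in $\mathcal H_{i,a}$ with probability at least $e^{-\omega}$. By Harris's inequality,

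$$\mathbb P\big(V^*_{p^*}\in\mathcal I(\mathcal H^*)\big)\ge e^{-kM\omega}\ge e^{-pNM/32}>e^{-p^*|V^*|/16}.$$

By Proposition 7, $\mathcal H^*$ has a cover $\mathcal G^*$ with

$$w_{q^*}(\mathcal G^*)<q^*|V^*|/4=qNM/2.\tag{9}$$

**Step 2: the singletons of $\mathcal G^*$ fill few fibres.** Let $X=\{x:\{x\}\in\mathcal G^*\}$. By (9), its density $\xi=|X|/|V^*|$ is less than $1/4$. Call a fibre *heavy* if at least half of its points lie in $X$.

Give $V^*$ the uniform measure and put $\varphi_i=\mathbb E[\mathbf 1_X\mid x_i]-\xi$. This is the orthogonal projection of $\mathbf 1_X-\xi$ onto the space of mean-zero functions of $x_i$. These $k$ spaces are mutually orthogonal, so
$$\sum_{i=1}^k\mathbb E\,\varphi_i^2\le\xi(1-\xi)\le\tfrac14.$$
On a heavy fibre $\Phi_{i,a,v}$ we have $\varphi_i\ge1/4$, so that fibre contributes at least $1/(16NM)$ to the sum. Writing $h_{i,a}$ for the number of $v\in V$ for which $\Phi_{i,a,v}$ is heavy, we conclude that

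$$\sum_{i,a}h_{i,a}\le4NM.\tag{10}$$

**Step 3: each block yields a cover of $\mathcal H$.** Let $\mathcal G_{i,a}$ consist of the members of $\mathcal G^*$ that are contained in $\Phi_{i,a}$ and in no other block. These families are pairwise disjoint. We claim that

$$c_q(\mathcal H)\le q\,h_{i,a}+2\,w_{q^*}(\mathcal G_{i,a})\qquad\text{for all }i,a.\tag{11}$$

Fix $i$ and $a$. For each $v$ whose fibre is not heavy, choose $x^v$ uniformly and independently from $\Phi_{i,a,v}\setminus X$. Let $R$ be the set of chosen points. Each choice is made among more than $n/2$ points, so $\mathbb P(T\subseteq R)\le(2/n)^{|T|}$ for every $T\subseteq V^*$. Consequently, the random variable
$$Z=\sum_{T\in\mathcal G_{i,a},\ T\subseteq R}q^{|T|}$$
satisfies $\mathbb EZ\le w_{q^*}(\mathcal G_{i,a})$.

Call $R$ *separated* if no two of its points lie in a common block other than $\Phi_{i,a}$. For $j\ne i$, each block $\Phi_{j,b}$ contains a $1/M$ fraction of $\Phi_{i,a,v}$. So for a given $j\neq i$, two given points of $R$ share a block $\Phi_{j,b}$ with probability at most $2/M$. Hence $R$ is separated with probability at least
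$$1-\binom N2\frac{2k}{M}\ge\frac12.$$
Since $Z\ge0$, we can fix a separated $R$ with $Z\le2w_{q^*}(\mathcal G_{i,a})$.

Now take the singletons $\{v\}$ whose fibres are heavy. Take also the images under $x^v\mapsto v$ of the members of $\mathcal G_{i,a}$ contained in $R$. This family has $q$-weight at most $qh_{i,a}+Z$.

To see that it covers $\mathcal H$, let $E$ be an edge none of whose vertices has a heavy fibre. Then $\{x^v:v\in E\}$ is an edge of $\mathcal H^*$, so it contains some $T\in\mathcal G^*$. Since $R\cap X=\emptyset$, we have $|T|\ge2$. Since $R$ is separated, it follows that $T\in\mathcal G_{i,a}$. The image of $T$ lies in $E$, which proves (11).

**Conclusion.** Sum (11) over the $kM$ blocks. By (9) and (10),
$$kM\,c_q(\mathcal H)\le4qNM+qNM.$$
Thus $c_q(\mathcal H)\le5qN/k\le320(q/p)\omega$, which is (8). ∎

## 5. Sharpness and consequences

We use the following standard observation. Suppose that a random edge $R$ of $\mathcal H$ satisfies, for some $\lambda>0$,

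$$\mathbb P(T\subseteq R)\le q^{|T|}/\lambda\qquad\text{for all nonempty }T\subseteq V.\tag{12}$$

Summing over the members of a cover gives $c_q(\mathcal H)\ge\lambda$.

### Sharpness

Let $V$ be the union of $r$ disjoint sets of size $n$, and let the edges be the sets with exactly one vertex in each. Put $q=1/n$. A uniformly random edge satisfies (12) with $\lambda=1$, so $c_q(\mathcal H)\ge1$.

Take $p=\frac12q\log r$. As $n\to\infty$, we have $r(1-p)^n\to\sqrt r>1$. For large $n$, therefore,

$$\mathbb P\big(V_p\in\mathcal I(\mathcal H)\big)=1-\big(1-(1-p)^n\big)^r\ge1-e^{-1}>e^{-c_q(\mathcal H)}.$$

This recovers the known lower bound, in the form $K(r)\ge\frac12\log r$.

The same example shows that Theorem 2(a) has optimal dependence on $r$. Section 4 uses $\kappa$ only through Theorem 2(a) with $\delta=1/8$. If that statement held with some $\kappa'\ge1$ in place of $\kappa$, then Theorem 1 would hold whenever $p\ge2^{12}\kappa'q$. The example forces $\kappa'>2^{-13}\log r$.

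### A Janson-type inequality for spread measures

Theorem 1 and the observation above give the following.

**Corollary 8.** *If $\mathcal H$ is $r$-bounded, some random edge satisfies (12), and $2^{37}q\log r\le p<1$, then*
$$\mathbb P\big(V_p\in\mathcal I(\mathcal H)\big)\le\exp\Big(-\frac{\lambda p}{320q}\Big).$$

The case $\lambda=1$ contains the spread theorem of Frankston, Kahn, Narayanan and Park [6].

For example, let $F$ be any graph with at most $n$ vertices and at least two edges. Write $N(J,G)$ for the number of copies of $J$ in $G$. A uniformly random copy of $F$ in $K_n$ contains a given copy of $J$ with probability $N(J,F)/N(J,K_n)$. With $q=p/(2^{37}\log e(F))$, Corollary 8 gives

$$\mathbb P\big(G(n,p)\text{ contains no copy of }F\big)\le\exp\Big(-\min_{J}\frac{N(J,K_n)\,q^{e(J)}}{N(J,F)}\Big),$$

where $J$ ranges over the nonempty subgraphs of $F$ without isolated vertices. For fixed $F$, this is the bound of Janson, Łuczak and Ruciński [8], up to the constant in the exponent. Here $F$ may grow with $n$, and may even be spanning. The inequality is a large-deviation form of the threshold bound of Mossel, Niles-Weed, Sun and Zadik [10].

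### Resilience

Let $\tau(\mathcal H)$ be the least number of vertices whose deletion destroys every edge. The next result determines the typical value of $\tau(\mathcal H[V_p])$ up to a logarithmic change of density.

**Corollary 9.** *Let $\mathcal H$ be $r$-bounded. Then $\mathbb E\,\tau(\mathcal H[V_q])\le c_q(\mathcal H)$. If $2^{38}q\log r\le p\le1$ and $\mu=(p/q)\,c_q(\mathcal H)$, then*
$$\mathbb P\big(\tau(\mathcal H[V_p])\le\mu/1000\big)\le e^{-\mu/2000}.$$

*Proof.* For the first statement, fix an optimal cover and delete one vertex from each of its members contained in $V_q$.

For the second, generate $V_{p/2}$ by keeping each element of $V_p$ independently with probability $1/2$. If $\tau(\mathcal H[V_p])\le t$, the result is independent with conditional probability at least $2^{-t}$. By Theorem 1 at density $p/2$,
$$\mathbb P\big(\tau(\mathcal H[V_p])\le t\big)\le2^te^{-\mu/640}.$$
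Now take $t=\mu/1000$. ∎

### A remaining question

The covers in Theorem 2(a), like those in [5, Section 7], may contain singletons. The first container lemma of [5] gives covers of weight at most $q|C|$ with no singletons, using fingerprints of size $8r^2qN$. Our argument does not decide whether $r^2$ can be replaced by $\log r$ in that formulation.
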